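\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amsfonts}
\usepackage{hyperref}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\one}{\mathbf{1}}
\def\RR{\mathbb{R}}
\def\LL{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Uniqueness of self-similar profiles with finite mass or fat tails for Smoluchowski's coagulation equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the self-similar solutions of Smoluchowski's equation for the kernels $a(x,y)=x^\alpha y^\beta+x^\beta y^\alpha$, where $-1<\alpha\le\beta<1$ and $\alpha+\beta<1$. When $\alpha\le0$ we prove that, for every decay exponent $\rho\in(\max\{\beta,0\},1]$, the self-similar profile is unique up to a change of scale. This covers both finite mass and fat tails, and involves no smallness condition and no assumption on the values of moments. When $\alpha>0$ we prove that the mass determines the profile if $3\alpha\le\beta\le3/5$. The first result comes from a maximum principle for a weighted primitive of the profile, and the second from an energy identity for its Laplace transforms.
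\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Smoluchowski's equation}

Smoluchowski's equation describes a population of clusters which grow by merging in pairs. If $f(t,y)$ is the density of clusters of size $y>0$ at time $t$, it reads $\partial_tf=C(f,f)$, where
\[
C(f,f)(y):=\frac12\int_0^ya(z,y-z)f(z)f(y-z)\,dz-f(y)\int_0^\infty a(y,z)f(z)\,dz .
\]
We work throughout with the kernels
\begin{equation}\label{eq:kernel}
a(x,y):=x^\alpha y^\beta+x^\beta y^\alpha,\qquad -1<\alpha\le\beta<1,\qquad \lambda:=\alpha+\beta<1,
\end{equation}
and we write $\mu:=\beta-\alpha$, $\beta_+:=\max\{\beta,0\}$ and $M_k[g]:=\int_0^\infty y^kg(y)\,dy$.

A function $f(t,y)=s(t)^{-1-\rho}g(y/s(t))$, with $\dot s=s^{1+\lambda-\rho}$, is a solution when the \emph{profile} $g$ satisfies
\begin{equation}\label{eq:profile}
(1+\rho)g+y\,\partial_yg+C(g,g)=0 .
\end{equation}
The value $\rho=1$ corresponds to solutions with finite mass $M_1$. Values $\rho<1$ correspond to \emph{fat tails}, which decay like $y^{-1-\rho}$. If $g$ solves \eqref{eq:profile}, so does
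\begin{equation}\label{eq:scaling}
g^\theta(y):=\theta^{-1-\lambda}g(y/\theta)\quad(\theta>0),\qquad\text{and}\qquad M_k[g^\theta]=\theta^{k-\lambda}M_k[g].
\end{equation}

According to the dynamical scaling hypothesis \cite{vDE}, these solutions govern the long-time behavior of the equation. For the constant kernel this is a theorem of Menon and Pego \cite{MP}: there is one profile for each $\rho\in(0,1]$, up to \eqref{eq:scaling}, and its domain of attraction is known. For the kernels \eqref{eq:kernel}, profiles with finite mass were constructed in \cite{FL05,EMR,EM}. Profiles with fat tails exist for every $\rho\in(\beta_+,1)$, by \cite{NV} if $\alpha=0$ and by \cite{NTV1} if $\alpha<0$. The question addressed here is whether they are unique.

\subsection{Description of the main results}

The precise notion of profile is given in definition~\ref{dfn:profile}. Our main result settles the question for $\alpha\le0$, in the whole range of $\rho$ covered by the existence theorems above.

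\begin{thm}\label{thm:main}
Let the kernel be given by \eqref{eq:kernel} with $\alpha\le0$, and let $\beta_+<\rho\le1$. If $g_1$ and $g_2$ are two $\rho$-profiles, then $g_2=g_1^\theta$ for some $\theta>0$.
\end{thm}

The scaling \eqref{eq:scaling} multiplies the mass by $\theta^{1-\lambda}$, and the constant in a tail $cy^{-1-\rho}$ by $\theta^{\rho-\lambda}$. Hence, for $\alpha\le0$, \emph{a finite-mass profile is determined by its mass, and a fat-tailed profile by its tail.}

The closest earlier results are the following.
\begin{enumerate}
\item Ca\~nizo and Mischler \cite{CM} conjectured that the mass determines the profile for the kernels \eqref{eq:kernel} with $\abs\lambda<1$. They proved uniqueness under extra hypotheses: equality of the masses and of $M_\lambda$ if $\alpha=0$, and equality of $M_\alpha$, $M_\beta$ and of the asymptotics at $y=0$ if $\alpha<0$. Theorem~\ref{thm:main} proves their conjecture in both cases.
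\item Lauren\c cot \cite{L} proved uniqueness with finite mass on the half-line $\alpha=\beta<0$.
\item For small perturbations of the constant kernel, uniqueness was proved in \cite{NTV2,CT} for finite mass and in \cite{T} for fat tails.
\end{enumerate}

For $\alpha>0$ the situation is different. Profiles are expected to behave like $y^{-1-\lambda}$ at the origin, with oscillating corrections \cite{vDE,MNV}, and the method of \cite{CM} does not apply. In this case we prove:

\begin{thm}\label{thm:positive}
Let the kernel be given by \eqref{eq:kernel} with $0<3\alpha\le\beta\le3/5$. Then two finite-mass profiles with the same mass are equal.
\end{thm}

\begin{rem}
We do not prove the conjecture of \cite{CM} for the remaining exponents with $\alpha>0$, and we prove nothing about convergence of time-dependent solutions.
\end{rem}

\subsection{Tools and method of proof}

The difference $h$ of two profiles solves a linear equation $\LL h=0$. For $\alpha\le0$ we show that this equation has a maximum principle, when it is written in terms of
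\[
\int_x^\infty y^\alpha h(y)\,dy\quad\text{if }\beta<0,\qquad\text{or}\qquad
\int_x^\infty y^\alpha(y^\nu-x^\nu)h(y)\,dy\quad\text{if }\beta\ge0,
\]
where $\nu:=\min\{\mu,1\}$. We then rescale one of the profiles until it touches the other, as in the sliding method of Berestycki and Nirenberg \cite{BN}. Contact can occur only at $x=0$, so a single moment decides the order of two profiles. Contact at infinity is excluded by a barrier which decays more slowly than any profile. Thus no tail asymptotics are needed, and all $\rho$ are treated together. The first of the two primitives, and the normalization of $M_\alpha$, were used in an $L^1$ estimate by Lauren\c cot \cite{L}, following \cite{FL06}.

For $\alpha>0$ we use Laplace transforms, as in \cite{MP}. In the variable $\log q$, the difference of two profiles solves an equation with three terms, each of them a convolution multiplied by a coefficient. We multiply it by a primitive of one of the terms and obtain a positive quadratic form. This device is akin to Popov's multiplier in control theory \cite{P}, and to the monotonicity formula behind the uniqueness theorem of Frank, Lenzmann and Silvestre \cite{FLS}.

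\subsection{Organization of the paper}

Section~\ref{sec:prelim} defines profiles and collects the bounds we need. The maximum principle is proved in section~\ref{sec:max}, and theorem~\ref{thm:main} in section~\ref{sec:unique}. Section~\ref{sec:rewrite} rewrites the equation for $\alpha>0$, and section~\ref{sec:positive} proves theorem~\ref{thm:positive}. An elementary inequality is left to the appendix.

\section{Preliminaries: self-similar profiles}\label{sec:prelim}

Define the mass flux
\[
J[h,g](x):=\int_0^x\int_{x-y}^\infty y\,a(y,z)\,h(y)g(z)\,dz\,dy .
\]
Since $yC(g,g)=-\partial_yJ[g,g]$, we may multiply \eqref{eq:profile} by $y$ and integrate. If no mass enters from $y=0$ this gives \eqref{eq:flux} below.

\begin{dfn}[Self-similar profile]\label{dfn:profile}
Let $\beta_+<\rho\le1$. A \emph{$\rho$-profile} is a measurable function $g\ge0$ on $(0,\infty)$, not zero a.e., such that
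\[
\int_0^1(y+y^{1+\alpha})g(y)\,dy+\int_1^\infty y^{\beta_+}g(y)\,dy<\infty
\]
and
\begin{equation}\label{eq:flux}
x^2g(x)=(1-\rho)\int_0^xyg(y)\,dy+J[g,g](x)\quad\text{for almost all }x>0 .
\end{equation}
A \emph{finite-mass profile} is a $1$-profile for which $M_1$, $M_{1+\alpha}$ and $M_{1+\beta}$ are finite.
\end{dfn}

\begin{rem}
The nonzero profiles of \cite{CM}, multiplied by $1-\lambda$, are finite-mass profiles in this sense. Indeed, they have these three moments and solve \eqref{eq:profile} with $\rho=1$ as distributions, so $x^2g-J[g,g]$ is a constant. Both $xg$ and $J[g,g]$ are integrable, because $\int J[g,g]=2M_{1+\alpha}M_{1+\beta}$. Dividing by $x$ and integrating on $(1,\infty)$ shows that the constant is zero.
\end{rem}

For a profile $g$ and $q>0$ set
\[
A_k(q):=\int_0^\infty(1-e^{-qy})\,y^kg(y)\,dy\quad(k=0,\alpha,\beta),\qquad \phi:=A_0 .
\]
These functions are positive, increasing and concave, and they vanish at $q=0$. The Laplace transform of \eqref{eq:flux} is $-q\phi''=(1-\rho)\phi'+(A_\alpha A_\beta)'$. Since $0\le q\phi'\le\phi$, integrating from $0$ gives
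\begin{equation}\label{eq:laplace}
\rho\phi-q\phi'=A_\alpha A_\beta .
\end{equation}

\begin{lem}\label{lem:moments}
Assume $\alpha\le0$ and let $g$ be a $\rho$-profile. Then $g$ has unbounded support, and $M_k[g]<\infty$ for $\lambda\le k<\rho$. If $\alpha<0$, then $M_k[g]<\infty$ for all $k<\rho$, and $g$ may be taken continuous, with \eqref{eq:flux} valid for all $x>0$.
\end{lem}

\begin{proof}
If the support of $g$ had a largest point $s$, then $J[g,g]$ would be positive on $(s,2s)$, contradicting \eqref{eq:flux}.

For $q\le1$, concavity gives $\phi(q)\ge q\phi(1)$. Hence $A_\alpha(q)\le\phi(q)+q\int_0^1y^{1+\alpha}g\le C\phi(q)$. As $A_\beta(0)=0$, equation \eqref{eq:laplace} shows that $q\phi'/\phi\to\rho$ when $q\to0$. Thus $\int_{1/q}^\infty g\le C\phi(q)=O(q^k)$ for every $k<\rho$, and all these moments converge at infinity.

If $\alpha=0$, then \eqref{eq:laplace} gives $A_\beta\le\rho$, so $M_\lambda[g]\le\rho$. If $\alpha<0$, let $Q(x):=\int_0^xy^{1+\alpha}g$ and $c:=\int_1^\infty z^\beta g>0$. For $x<1$ we have $J[g,g]\ge cQ$, so $Q'\ge cx^{\alpha-1}Q$ by \eqref{eq:flux}. Therefore $Q(x)\le C\exp(-cx^\alpha/\abs\alpha)$, and all moments converge at $0$. Finally, $J[g,g]$ is then a sum of two convolutions of a locally integrable function with a bounded one, and so it is continuous.
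\end{proof}

\begin{lem}\label{lem:bounds}
Assume $\alpha>0$ and let $g$ be a finite-mass profile. Then $A_\beta\le Cq^\alpha$ and $A_\alpha\le Cq^\beta$, and $M_k[g]<\infty$ for $\lambda<k\le1+\beta$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{eq:F}
F(q):=\phi-q\phi'=\int_0^\infty P(qy)g(y)\,dy,\qquad P(s):=1-(1+s)e^{-s}.
\end{equation}
For $0\le k\le1$ one has $P(s)\le Cs^k(1-e^{-s})$. So $F\le Cq^\alpha A_\alpha$ and $F\le Cq^\beta A_\beta$, and the two bounds follow from $F=A_\alpha A_\beta$. The first one gives $\int_x^\infty y^\beta g\le Cx^{-\alpha}$, so the moments of order $k>\lambda$ converge at $0$.
\end{proof}

\section{A maximum principle for kernels with $\alpha\le0$}\label{sec:max}

In this section $\alpha\le0$, $(\alpha,\beta)\ne(0,0)$, and $\rho\in(\beta_+,1]$ is fixed. We take two $\rho$-profiles $g_1,g_2$ and put $\bar g:=(g_1+g_2)/2$. We define an exponent $\gamma$, a primitive $W[h]$ and a linear operator $\LL$, according to the sign of $\beta$.

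\paragraph{Case $\beta<0$.} Set $\gamma:=\alpha$ and
\begin{gather*}
W[h](x):=\int_x^\infty y^\alpha h(y)\,dy,\\
\LL h(x):=x^2h(x)-(1-\rho)\int_0^xyh(y)\,dy-J[h,\bar g](x)-J[\bar g,h](x).
\end{gather*}

\paragraph{Case $\beta\ge0$.} Set $\nu:=\min\{\mu,1\}$, $\gamma:=\alpha+\nu=\min\{\beta,1+\alpha\}$ and
\begin{gather*}
W[h](x):=\int_x^\infty y^\alpha(y^\nu-x^\nu)h(y)\,dy,\\
\LL h(x):=\rho x\int_x^\infty h-(1-\rho)\int_0^xyh-\iint a(y,z)\Lambda_x(y,z)h(y)\bar g(z)\,dy\,dz,
\end{gather*}
where
\[
\Lambda_x(y,z):=(y+z-x)_+-(y-x)_+-(z-x)_+=
\begin{cases}(y-(x-z)_+)_+&\text{if }y\le x,\\ \min\{x,z\}&\text{if }y\ge x.\end{cases}
\]
Note that $0\le\Lambda_x\le\min\{x,y,z\}$, and that $\Lambda_x=0$ when $y+z\le x$.

\medskip
In both cases
\begin{equation}\label{eq:L0}
\LL(g_2-g_1)=0\quad\text{on }(0,\infty).
\end{equation}
For $\beta<0$ this is the difference of the equations \eqref{eq:flux}. For $\beta\ge0$, write \eqref{eq:flux} at the point $s$, multiply by $x/s^2$, integrate over $s>x$ and symmetrize. This gives
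\[
\rho x\int_x^\infty g-(1-\rho)\int_0^xyg=\frac12\iint a(y,z)\Lambda_x(y,z)g(y)g(z)\,dy\,dz,
\]
and we take the difference of these equations.

For a profile $g$, the function $W[g]$ is positive, continuous and nonincreasing on $[0,\infty)$, and it determines $g$. Moreover,
\begin{equation}\label{eq:Wscaling}
W[g](0)=M_\gamma[g],\qquad W[g^\theta](x)=\theta^{\gamma-\lambda}W[g](x/\theta).
\end{equation}
Observe that $\gamma>\lambda$ if $\alpha<0$, while $\gamma=\lambda$ if $\alpha=0$.

Finally, we fix $r\in(\beta_+,\rho)$ and define the barrier $\Phi(y):=y^{-1-r}\one_{y>1}$.

\begin{lem}[Maximum principle]\label{lem:max}
Let $h=g_2-g_1+N\Phi$ with $N\ge0$. Assume that $W:=W[h]$ is nonnegative on $[0,\infty)$ and vanishes at a point $x>0$, with $x>1$ if $N>0$. Then $\LL h(x)\le0$, and the inequality is strict if $W(0)>0$.
\end{lem}

\begin{proof}
In both cases $W$ is differentiable at $x$, so $W(x)=W'(x)=0$. All integrals below converge absolutely by lemma~\ref{lem:moments}. Using $a(y,z)=y^\alpha(z^\beta+z^\alpha y^\mu)$, we will write
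\begin{equation}\label{eq:split}
-\LL h(x)=\int_0^\infty y^\alpha\Theta_0(y)h(y)\,dy+\int_0^\infty\bar g(z)\int_0^\infty y^\alpha\Theta_z(y)h(y)\,dy\,dz .
\end{equation}
It is enough to show that each integral in $y$ is nonnegative, and that it is positive for $z>x$ if $W(0)>0$, since $\bar g$ has unbounded support.

\emph{Case $\beta<0$.} Here $W'(x)=0$ means that $h(x)=0$. So \eqref{eq:split} holds with
\[
\Theta_0=(1-\rho)y^{1-\alpha}\one_{y<x},\qquad
\Theta_z=(z^\beta+z^\alpha y^\mu)(y\one_{y<x}+z\one_{z<x})\one_{y+z>x}.
\]
Each of these functions $\Theta$ tends to $0$ at $y=0$ and is nondecreasing on $(0,x)$ and on $(x,\infty)$. Hence, almost everywhere,
\[
\Theta(y)=\int\one_{y>s}\,m(ds)+j\one_{y>x}
\]
for a measure $m\ge0$ and some $j\in\RR$. Therefore
\[
\int_0^\infty y^\alpha\Theta h\,dy=\int W\,dm+jW(x)=\int W\,dm\ge0 .
\]
If $z>x$, then $\Theta_z$ is strictly increasing on $(0,x)$, so the integral is positive when $W(0)>0$.

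\emph{Case $\beta\ge0$.} Now \eqref{eq:split} holds with
\[
\Theta_0=(1-\rho)y^{1-\alpha}\one_{y<x}-\rho xy^{-\alpha}\one_{y>x},\qquad
\Theta_z=(z^\beta+z^\alpha y^\mu)\Lambda_x(y,z).
\]
Consider them as functions of $\xi:=y^\nu$, and let $\xi_0:=x^\nu$. Since $\abs\alpha\le\nu\le\min\{\mu,1\}$, the functions $(y-c)_+$, $y^\mu$ and $y^{1-\alpha}$ are nonnegative, nondecreasing and convex in $\xi$, and so are their products. The function $-y^{-\alpha}$ is also convex in $\xi$. Hence each $\Theta$ is convex on $(0,\xi_0)$ and on $(\xi_0,\infty)$, with finite one-sided limits and derivatives at $\xi_0$. It vanishes at $0$ and is nonnegative on $(0,\xi_0)$. Consequently
\[
\Theta=\int(\xi-s^\nu)_+\,m(ds)+j_1(\xi-\xi_0)_++j_0\one_{\xi>\xi_0}
\]
for a measure $m\ge0$ on $[0,\infty)$ and some $j_0,j_1\in\RR$. As $W'(x)=-\nu x^{\nu-1}\int_x^\infty y^\alpha h$, we obtain
\[
\int_0^\infty y^\alpha\Theta h\,dy=\int W\,dm+j_1W(x)-\frac{j_0W'(x)}{\nu x^{\nu-1}}=\int W\,dm\ge0 .
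\]
If $z>x$, then $\Theta_z=z^\beta y+z^\alpha y^{1+\mu}$ for $y<x$. This is strictly convex in $\xi$, so the integral is positive when $W(0)>0$.
\end{proof}

\begin{lem}[Barrier]\label{lem:barrier}
There is $R>1$ such that $\LL\Phi>0$ on $[R,\infty)$. It depends on $\bar g$ only through upper bounds on finitely many moments $M_k[\bar g]$ with $\lambda<k<\rho$.
\end{lem}

\begin{proof}
For $x>1$, the terms of $\LL\Phi$ which do not contain $\bar g$ add up to at least $\frac{\rho-r}{1-r}x^{1-r}$. We show that the others are $O(x^{1-r-\epsilon})$ for some small $\epsilon>0$. Note that $M_k[\Phi]<\infty$ for $k<r$.

If $\beta\ge0$, we use that $\Lambda_x\le x^{1-k-l}y^kz^l$ whenever $k,l\ge0$ and $k+l\le1$. For the part $y^\beta z^\alpha$ of the kernel take $(k,l)=(r-\beta-\epsilon,\beta+2\epsilon)$, and for the part $y^\alpha z^\beta$ take $(k,l)=(r-\epsilon,2\epsilon)$. The double integral is then at most
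\[
x^{1-r-\epsilon}\big(M_{r-\epsilon}[\Phi]M_{\lambda+2\epsilon}[\bar g]+M_{\alpha+r-\epsilon}[\Phi]M_{\beta+2\epsilon}[\bar g]\big).
\]

If $\beta<0$, then $a(y,z)\le y^\beta(z^\alpha+z^\beta)$ for $y>1$. Also, $y+z>x$ forces $y>x/2$ or $z>x/2$. So for $x\ge2$,
\begin{align*}
J[\Phi,\bar g]+J[\bar g,\Phi]&\le2x\iint_{y+z>x}y^\beta(z^\alpha+z^\beta)\Phi(y)\bar g(z)\,dy\,dz\\
&\le Cx^{1+\beta-r}\big(M_\alpha[\bar g]+M_\beta[\bar g]\big)+Cx^{1-r-\epsilon}M_{r+\epsilon}[\bar g].
\end{align*}
In both cases the moments of $\bar g$ which appear have their orders in $(\lambda,\rho)$.
\end{proof}

\begin{lem}\label{lem:tail}
Let $R$ be as in lemma~\ref{lem:barrier}. If $W[g_1]\le W[g_2]$ on $[0,R]$, then $W[g_1]\le W[g_2]$ on $[0,\infty)$.
\end{lem}

\begin{proof}
The function $W[\Phi]$ is continuous and positive, and equals $cx^{\gamma-r}$ for $x\ge1$. For $r<k<\rho$ we have $W[g_i](x)\le x^{\gamma-k}M_k[g_i]$. Hence $W[g_1-g_2]/W[\Phi]$ tends to $0$ at infinity. If its supremum $N$ were positive, it would be attained at some $x>R$. Lemma~\ref{lem:max} and \eqref{eq:L0} would then give $N\LL\Phi(x)\le0$, a contradiction.
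\end{proof}

\section{Uniqueness for kernels with $\alpha\le0$}\label{sec:unique}

Theorem~\ref{thm:main} will follow from the next proposition, which says that one moment orders the profiles.

\begin{prp}\label{prp:order}
In the setting of section~\ref{sec:max}, if $M_\gamma[g_1]<M_\gamma[g_2]$, then $W[g_1]\le W[g_2]$ on $[0,\infty)$.
\end{prp}

\begin{proof}
Let $S$ be the set of $\theta\in(0,1]$ such that $W[g_1^\theta]\le W[g_2]$ on $[0,\infty)$. By \eqref{eq:scaling}, each moment of $g_1^\theta$ of order $k\in(\lambda,\rho)$ is bounded uniformly in $\theta\le1$. So lemma~\ref{lem:tail} applies to all pairs $(g_1^\theta,g_2)$ with the same $R$. Also, since $\gamma\ge\lambda$,
\begin{equation}\label{eq:at0}
W[g_1^\theta](x)\le M_\gamma[g_1]<W[g_2](0)\qquad\text{for all }x\ge0,\ \theta\le1 .
\end{equation}

\emph{The set $S$ is not empty.} By \eqref{eq:at0} there is $\delta>0$ such that the desired inequality holds on $[0,\delta]$ for all $\theta\le1$. On $[\delta,R]$ we have $W[g_1^\theta]\le W[g_1](\delta/\theta)$, which tends to $0$ with $\theta$, while $W[g_2]\ge W[g_2](R)>0$. Lemma~\ref{lem:tail} shows that small values of $\theta$ belong to $S$.

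\emph{The set $S$ is open in $(0,1]$.} Let $\theta\in S$. By \eqref{eq:at0}, \eqref{eq:L0} and the strict inequality in lemma~\ref{lem:max}, the function $W[g_2-g_1^\theta]$ has no zero. Its positivity on $[0,R]$ persists for nearby values of $\theta$, by \eqref{eq:Wscaling}. Lemma~\ref{lem:tail} shows that these values belong to $S$.

As $S$ is clearly closed in $(0,1]$, we conclude that $1\in S$.
\end{proof}

\subsection{Proof for $\alpha<0$}

Here $\gamma>\lambda$, so after rescaling $g_1$ we may assume that $M_\gamma[g_1]=M_\gamma[g_2]$. For $\theta<1$, proposition~\ref{prp:order} gives $W[g_1^\theta]\le W[g_2]$. Letting $\theta\to1$ we get $W[g_1]\le W[g_2]$. By symmetry $W[g_1]=W[g_2]$, and so $g_1=g_2$. \qed

\subsection{Proof for $\alpha=0$}

If $\beta=0$, the positive solutions of \eqref{eq:laplace} with $\phi(0)=0$ are $\phi=\rho cq^\rho/(1+cq^\rho)$, $c>0$, and the result follows. Assume then that $\beta=\lambda>0$.

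\paragraph{Step 1: The moments of order $\lambda$ are equal.}
Suppose that $M_\lambda[g_1]<M_\lambda[g_2]$. This moment is invariant under scaling, so proposition~\ref{prp:order} gives $W[g_1](x/\theta)\le W[g_2](x)$ for all $x,\theta>0$. Letting $\theta\to\infty$ and then $x\to\infty$ yields $M_\lambda[g_1]=0$, which is false. By symmetry, both moments have a common value $M$.

\paragraph{Step 2: Profiles with the same $M$.}
For $\rho=1$ and finite mass one may now apply \cite{CM}. The following version of their local argument works for all $\rho$. Let $\kappa:=\rho-M\ge0$ and, for $g=g_1$ or $g_2$, let $L(q):=\int_0^\infty e^{-qy}y^\beta g(y)\,dy$. By \eqref{eq:laplace} and Fubini's theorem,
\begin{equation}\label{eq:volterra}
q\phi'=(\kappa+L)\phi,\qquad L(q)=\frac1{\Gamma(1-\beta)}\int_q^\infty\phi'(s)(s-q)^{-\beta}\,ds .
\end{equation}
As $q\to\infty$ we have $\phi=o(q^\beta)$, because $M_\beta[g]<\infty$. Since $q^{-\kappa}\phi$ is increasing, $\delta:=(\beta-\kappa)/2$ is positive. From $L\to0$ we get $\phi=O(q^{\kappa+\delta})$, and then $L=O(q^{-\delta})$ by \eqref{eq:volterra}. Hence
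\[
\phi(q)=c\,q^\kappa\exp\Big(-\int_q^\infty L(s)\,\frac{ds}s\Big)\quad\text{for some }c>0 .
\]
Scaling multiplies $c$ by $\theta^{\kappa-\beta}$, so we may assume that $c$ is the same for both profiles.

For $Q\ge1$ let $N:=\sup_{q\ge Q}q^\delta\abs{L_1(q)-L_2(q)}<\infty$. Then $\abs{\phi_1'-\phi_2'}\le CNq^{\kappa-1-\delta}$ for $q\ge Q$, with $C$ independent of $Q$. By \eqref{eq:volterra}, $N\le C'Q^{\kappa-\beta}N$. So $L_1=L_2$ for large $q$, and therefore $g_1=g_2$. This completes the proof of theorem~\ref{thm:main}. \qed

\section{Rewriting the equation for kernels with $\alpha>0$}\label{sec:rewrite}

From now on $0<3\alpha\le\beta\le3/5$. We take two finite-mass profiles $g_1,g_2$ and rescale one of them so that $h:=g_2-g_1$ satisfies
\begin{equation}\label{eq:norm}
M_{1+\alpha}[h]=0 .
\end{equation}
We will prove that $h=0$. This gives theorem~\ref{thm:positive}, since scaling changes the mass.

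Let $\delta F$, $\delta A_k$ be the transforms of $h$, and $\bar A_k$ those of $\bar g=(g_1+g_2)/2$. In the variable $t:=\log q$ define
\begin{gather*}
p:=q^{-1-\alpha}\delta F,\qquad p_\alpha:=q^{-1}\delta A_\alpha,\qquad p_\beta:=q^{\mu-1}\delta A_\beta,\\
U:=q^{-\alpha}\bar A_\beta,\qquad V:=q^{-\beta}\bar A_\alpha .
\end{gather*}
Primes now denote derivatives in $t$. The difference of the equations $F=A_\alpha A_\beta$ is
\begin{equation}\label{eq:diff}
p=Up_\alpha+Vp_\beta .
\end{equation}
By lemma~\ref{lem:bounds}, $U$ and $V$ are bounded. By concavity of $\bar A_k$, so are $U'/U$ and $V'/V$. Moreover, $p$, $p_\alpha$ and $p_\beta$ are bounded by a multiple of
\[
E(t):=\min\{e^{\mu t},e^{-(1-\beta)t}\}.
\]
For $t>0$ this is again lemma~\ref{lem:bounds}. For $t<0$ it follows from $M_{1+\beta}[g_i]<\infty$, using $P(s)\le s^{1+\beta}$ for $p$, and \eqref{eq:norm} with $\abs{1-e^{-s}-s}\le s^{1+\mu}$ for $p_\alpha$.

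Write $\hat u(z):=\int_\RR e^{-zt}u(t)\,dt$ for $\beta-1<\re z<\mu$, and $s:=1+\alpha+z$. Fubini's theorem gives
\[
\hat p=\frac{\Gamma(2-s)}sM_s[h],\qquad
\hat p_\beta=\frac{\Gamma(\mu-z)}{1-\mu+z}M_s[h],\qquad
\hat p_\alpha=\frac{\Gamma(-z)}{1+z}M_s[h],
\]
the last one for $\re z<0$. In particular $\hat p_\beta(0)=0$ by \eqref{eq:norm}. So our multiplier
\[
D(t):=\int_{-\infty}^tp_\beta=-\int_t^\infty p_\beta
\]
is also $O(E)$, and $\hat D=\hat p_\beta/z$. Consequently
\begin{align}
\hat D&=\frac{K(s)}z\,\hat p,&K(s)&:=\frac s{s-\beta}\,\frac{\Gamma(1+\beta-s)}{\Gamma(2-s)},\label{eq:K}\\
\hat p_\alpha&=-T(z)\hat D,&T(z)&:=\frac{1-\mu+z}{1+z}\,\frac{\Gamma(1-z)}{\Gamma(\mu-z)}.\label{eq:T}
\end{align}

\begin{lem}\label{lem:fractions}
There are constants $c_n>0$, and $\tau_j>0$ with $\sum\tau_j/\abs j<\infty$, such that
\begin{align}
\Gamma(2-\beta)K(s)&=\frac\beta{s-\beta}+\frac{1-\beta^2}{1+\beta-s}+\sum_{n\ge1}\frac{c_n}{n+1+\beta-s},\label{eq:Kfrac}\\
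T(z)&=T(0)-\sum_{j\in I}\tau_j\frac z{j-z},\qquad I:=\{-1,1,2,3,\dots\}.\label{eq:Tfrac}
\end{align}
In particular, $T$ is concave on $(-1,1)$.
\end{lem}

\begin{proof}
Write $(1-u)^{-\beta}=\sum_{n\ge0}b_nu^n$ and $s_n:=n+1+\beta$. Then $b_0=1$, $b_n>0$ and $\sum b_n/(n+1)=1/(1-\beta)$. Euler's Beta integral gives
\[
\frac{\Gamma(1-\beta)\Gamma(1+\beta-s)}{\Gamma(2-s)}=\sum_{n\ge0}\frac{b_n}{s_n-s}.
\]
Now \eqref{eq:Kfrac} follows from
\[
\frac s{(s-\beta)(s_n-s)}=\frac1{n+1}\Big(\frac\beta{s-\beta}+\frac{s_n}{s_n-s}\Big).
\]
In the same way, $\Gamma(\mu)\Gamma(1-z)/\Gamma(1+\mu-z)=\sum_{j\ge1}d_j/(j-z)$, where $d_j>0$ and $\sum d_j/j<\infty$. Multiplying by $(1-\mu+z)(\mu-z)/(1+z)$ and using
\[
\frac{(1-\mu+z)(\mu-z)}{(1+z)(j-z)}=\frac{\mu(1-\mu)}j+\frac{\mu(1+\mu)}{j+1}\,\frac z{1+z}-\frac{(j+1-\mu)(j-\mu)}{j(j+1)}\,\frac z{j-z},
\]
we obtain \eqref{eq:Tfrac}.
\end{proof}

\section{Uniqueness for kernels with $\alpha>0$}\label{sec:positive}

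We keep the notation of the previous section and set
\[
\epsilon:=\frac\mu4-\frac\alpha2 .
\]
The hypothesis $3\alpha\le\beta$ says that $\epsilon\ge0$, and clearly $\epsilon<\mu$. Multiplying \eqref{eq:diff} by $e^{-2\epsilon t}D$ and integrating gives
\begin{equation}\label{eq:energy}
\int e^{-2\epsilon t}Dp\,dt-\int e^{-2\epsilon t}UDp_\alpha\,dt-\int e^{-2\epsilon t}VDD'\,dt=0 .
\end{equation}
The bounds by $E$ make these integrals convergent, and they make all boundary terms below vanish.

\paragraph{Step 1: The first term is positive unless $h=0$.}
By Plancherel's theorem and \eqref{eq:K}, with $z=\epsilon+i\xi$,
\[
\int e^{-2\epsilon t}Dp\,dt=\frac1{2\pi}\int\frac{\epsilon\re K(s)+\xi\im K(s)}{\epsilon^2+\xi^2}\,\abs{\hat p(z)}^2\,d\xi .
\]
Let $d:=1+\beta-\re s=(3\beta-\alpha)/4$, so that $0<d<1/2$ and $\re s-\beta=1-d$. Every term of \eqref{eq:Kfrac} has positive real part. For $\xi\ne0$,
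\[
\Gamma(2-\beta)\,\xi\im K(s)>\xi^2\Big(\frac{1-\beta^2}{d^2+\xi^2}-\frac\beta{(1-d)^2+\xi^2}\Big)>0,
\]
because $1-\beta^2>\beta$ for $\beta\le3/5$. So the integral is positive unless $p=0$. In that case $\partial_q\delta F=q\int y^2e^{-qy}h(y)\,dy$ vanishes, and $h=0$.

\paragraph{Step 2: Estimate for the second term.}
Define
\[
X_{-1}(t):=\int_0^\infty e^{-u}D(t-u)\,du,\qquad X_j(t):=j\int_0^\infty e^{-ju}D(t+u)\,du\quad(j\ge1).
\]
For all $j\in I$ we have $X_j'=j(X_j-D)$ and $\abs{D-X_j}\le CE/\abs j$. The transform of $D-X_j$ is $-z\hat D/(j-z)$. So \eqref{eq:T} and \eqref{eq:Tfrac} give
\[
-p_\alpha=T(0)D+\sum_{j\in I}\tau_j(D-X_j).
\]
Let $\omega:=e^{-2\epsilon t}U$ and $\zeta:=-\omega'/(2\omega)$. Then
\begin{equation}\label{eq:zeta}
\zeta=\frac\mu4-\frac{q\,\partial_q\bar A_\beta}{2\bar A_\beta}\in\Big(-\frac12,\frac14\Big).
\end{equation}
We integrate by parts, and then minimize pointwise over the value of $X_j$, which is possible because $\zeta/j<1$:
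\[
\int\omega D(D-X_j)\,dt=\int\omega\Big((D-X_j)^2-\frac\zeta jX_j^2\Big)dt\ge-\int\omega\,\frac\zeta{j-\zeta}\,D^2\,dt .
\]
Summing over $j$ and using \eqref{eq:Tfrac} once more,
\begin{equation}\label{eq:second}
-\int e^{-2\epsilon t}UDp_\alpha\,dt\ge\int e^{-2\epsilon t}U\,T(\zeta)\,D^2\,dt .
\end{equation}

\paragraph{Step 3: Final estimate.}
The third term of \eqref{eq:energy}, with its sign, equals $\frac12\int e^{-2\epsilon t}(V'-2\epsilon V)D^2\,dt$. In view of Step 1 and \eqref{eq:second}, it remains to prove that
\begin{equation}\label{eq:potential}
2U\,T(\zeta)+V'-2\epsilon V\ge0 .
\end{equation}
Fix $q$, let $\sigma(x):=x/(e^x-1)$, and let $\pi$ be the probability measure proportional to $(1-e^{-qy})y^\beta\bar g(y)\,dy$. By \eqref{eq:zeta}, and since $\beta+2\epsilon=3\mu/2$,
\[
\zeta=\int\Big(\frac\mu4-\frac{\sigma(qy)}2\Big)\pi(dy),\qquad
V'-2\epsilon V=U\int(qy)^{-\mu}\Big(\sigma(qy)-\frac{3\mu}2\Big)\pi(dy).
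\]
As $T$ is concave, \eqref{eq:potential} follows from Jensen's inequality and lemma~\ref{lem:ineq} below. Hence the first term of \eqref{eq:energy} is not positive, and $h=0$. This proves theorem~\ref{thm:positive}. \qed

\section{Appendix: an elementary inequality}

\begin{lem}\label{lem:ineq}
Let $0<\mu\le3/5$, and let $T$ be given by \eqref{eq:T}. For $x>0$ and $\sigma=x/(e^x-1)$,
\[
2T\Big(\frac\mu4-\frac\sigma2\Big)\ge x^{-\mu}\Big(\frac{3\mu}2-\sigma\Big).
\]
\end{lem}

\begin{proof}
We use that $\sigma(x)$ is convex and decreasing, with $1-x/2\le\sigma<1$. Put $b:=3\mu/2\le0.9$ and $z:=\mu/4-\sigma/2$. Then
\[
2T(z)=\frac{(2-b-\sigma)(b+\sigma)}{(2+b/3-\sigma)\,G}>0,\qquad G:=\frac{\Gamma(1+\mu-z)}{\Gamma(1-z)} .
\]
So we may assume that $\sigma<b$, and we must show that
\[
GH\le x^\mu,\qquad H:=\frac{b-\sigma}{b+\sigma}\cdot\frac{2+b/3-\sigma}{2-b-\sigma}.
\]
Both factors of $H$ increase with $b$, so
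\begin{equation}\label{eq:H}
H\le\frac{(0.9-\sigma)(2.3-\sigma)}{(0.9+\sigma)(1.1-\sigma)} .
\end{equation}
The digamma function $\psi$ is concave and increasing, so $\log G\le\mu\,\psi(1.15+\sigma/2)$. Since $\psi(1.46)<0$ and $\psi(1.6)<0.127$, we have $G\le1.08$ in all cases, and $G\le1$ if $\sigma\le0.62$.

\emph{Case $x\le1$.} Here $\sigma\ge0.58$, so $1.08\,(2.3-\sigma)/(0.9+\sigma)\le1.26$. Using \eqref{eq:H} and $\sigma\ge1-x/2$,
\[
GH\le1.26\,\frac{x-0.2}{x+0.2}\le\frac x{0.6+0.4x}\le x^{3/5}\le x^\mu .
\]
The second inequality is $0.496x^2-0.4552x+0.1512\ge0$, a quadratic with negative discriminant. The third is $x^{2/5}\le0.6+0.4x$.

\emph{Case $1\le x\le1.5$.} Here $0.43\le\sigma\le0.59$, so $G\le1$. On this interval $2\sigma^2-3.4\sigma+1.08\le0$, which says that the right-hand side of \eqref{eq:H} is at most $1$. Hence $GH\le1\le x^\mu$.

\emph{Case $x\ge1.5$.} Here $\sigma\le0.431$ and $G\le1$. From $\log\frac{b-\sigma}{b+\sigma}\le-2\sigma/b$ we get
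\[
\frac{\log H}\mu\le-\frac{4\sigma}{3\mu^2}+\int_{-1/2}^{3/2}\frac{du}{2-\sigma-\mu u}\le-3.7\sigma+\frac53\log\frac{2.3-\sigma}{1.1-\sigma},
\]
because the middle expression increases with $\mu$. The last expression is convex in $\sigma$. It is less than $1.23$ at $\sigma=0$ and less than $0.12$ at $\sigma=0.431$, so it is at most $1.23-2.5\sigma$.

It remains to check that $\log x+2.5\sigma\ge1.23$. This is clear for $x\ge3.43$. The tangent to $\sigma$ at $x=2$ gives $\sigma\ge0.72-0.21x$. The concave function $\log x+1.8-0.525x$ exceeds $1.23$ at $x=1.5$ and at $x=3.43$, and hence between these points.
\end{proof}

\end{document}
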